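# On the size of Cremer Julia sets with arbitrary rotation numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the orbits that stay forever near an irrationally indifferent fixed point of a rational map. We prove that they carry a probability measure giving mass at most $b^{1+\log^*(1/r)}r^2$ to every disk of radius $r$, where $b$ depends only on the degree. There is no condition on the rotation number or on the critical orbits. Thus every Cremer Julia set has positive area up to a factor that grows more slowly than any iterated logarithm. We also obtain lower bounds for the Lebesgue measure of filled-in Julia sets that are almost independent of the rotation number.

## 1. Introduction

Consider $P_\alpha(z)=e^{2\pi i\alpha}z+z^2$, where $\alpha=[a_1,a_2,\dots]\in(0,1)$ is irrational. For $\alpha$ of bounded type, McMullen [Mc2] showed that the orbits staying near the Siegel disk have full density along its boundary. Buff and Chéritat [BC] used this to construct Cremer Julia sets of positive area, and Qu, Qiao and Zhang [QQZ] extended the density theorem to certain numbers of unbounded type. An explicit condition for positive area was found recently [QQ].

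**Theorem A (Qiao and Qu).** *For all $M$ and $l$ there exists $p$ with the following property. Let $\alpha$ be a non-Brjuno number such that any two large indices $i>j$ with $a_i,a_j>M$ satisfy $i-j<l$ or $i-j\ge p$. Then $J(P_\alpha)$ has positive area.*

Chéritat asked whether a rational map with a Cremer point can have a Julia set of zero area. Qiao and Qu conjecture that no quadratic polynomial does; see [QQ, Section 1]. All the results above need long stretches of bounded entries. When every entry is large, the following is known [CDY].

**Theorem B (Cheraghi, DeZotti and Yang).** *There exists $N$ such that $J(P_\alpha)$ has Hausdorff dimension $2$ for every non-Herman number $\alpha$ with $a_j\ge N$ for all $j$.*

Our purpose is a bound that comes much closer to positive area and holds for all rotation numbers and all rational maps. For $x>0$, let $\log^*x$ be the least $k\ge0$ with $\log^{\circ k}x\le1$. For all $b>1$ and $k\geq 1$ we have $b^{\log^*x}=o(\log^{\circ k}x)$ as $x\to\infty$.

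Let $\mathcal R_d(\alpha)$ be the set of rational maps $f$ of degree $d\ge2$ that are holomorphic and injective on the unit disk $\mathbb D$, with $f(0)=0$ and $f'(0)=e^{2\pi i\alpha}$. Set
$$K(f):=\{z\in\mathbb D: f^{\circ n}(z)\in\mathbb D\text{ for all }n\ge0\}.$$

**Theorem 1.1.** *For every $d\ge2$ there exists $b>1$ such that, for every irrational $\alpha$ and every $f\in\mathcal R_d(\alpha)$, the set $K(f)$ carries a probability measure $\nu$ with*
$$\nu(\mathbb B(z,r))\le b^{\,1+\log^*(1/r)}\,r^2\qquad\text{for all }z\in\mathbb C,\ r>0.$$

**Theorem 1.2.** *Let $f$ be a rational map of degree at least $2$ with a Cremer cycle. There exists $b>1$ such that, for all small $\epsilon$, the $\epsilon$-neighborhood of $J(f)$ has area at least $b^{-\log^*(1/\epsilon)}$. Moreover, for every $k\ge1$, $J(f)$ has infinite Hausdorff measure for the gauge $r^2\log^{\circ k}(1/r)$.*

**Remark.** We do not prove that the area is positive, so Chéritat's question remains open. Our construction stays near the fixed point, and the postcritical set of $P_\alpha$ always has zero area [Li], so some loss is to be expected. We do not prove that $\log^*$ is its exact order. Some global hypothesis is also natural, since general germs can have hedgehogs of dimension $1$ [Bi].

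The same proof bounds the Lebesgue measure itself.

**Theorem 1.3.** *For every $d\ge2$ there exists $b>1$ such that the following holds. If $f\in\mathcal R_d(\alpha)$, $M\geq 1$, and at most $k$ of the entries $a_j$ exceed $M$, then*
$$\operatorname{area}(K(f))\ge b^{-1-k-\log^*M}.$$

For comparison, the conformal radius of the Siegel disk of $P_\alpha$ is of order $1/M$ when $\alpha=[M,M,\dots]$. Since $2P_\alpha(z/2)\in\mathcal R_2(\alpha)$ and the area of filled-in Julia sets is upper semicontinuous [BC, Proposition 2], the case $k=1$ also shows that the filled-in Julia set of $P_{p/q}$ has area at least $\frac14b^{-2-\log^*q}$.

The proof follows Yoccoz's renormalization [Yo] and tracks the height of points in successive half-planes. An entry that is moderate compared with the current height costs nothing. At a very large entry we keep only a definite proportion of the points, but their height is essentially exponentiated. So there are only $O(\log^*(1/r))$ losses above the scale $r$. The main difficulty is to make the proportion independent of the level. This follows from a Dirichlet integral estimate (Lemma 2.2), based on the fact that $f^{\circ q}$ has at most $(2d-2)q$ critical values.

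Several ideas come from earlier work.

- Comparing a near-identity iterate with a vector field in order to retain a proportion of the area is due to Buff and Chéritat [BC]. The vector field of Section 5 is a truncation of one introduced by Buff.
- The nested squares of Section 6 follow McMullen [Mc1] and [CDY]. Gauges of this kind for exponential maps appear in [Mc1, Pe].
- Dudko, Luo and Zhang [DLZ] bounded the multiplicity of parabolic renormalization limits for Zakeri polynomials, using pseudo-Siegel disks. Corollary 4.2 plays that role here.
- The critical values of $f^{\circ q}$ and the lemniscates of $f^{\circ q}-\mathrm{id}$ are also used together in [Br].

## 2. Inverse branches close to the identity

### 2.1. Basic notations

1. $\mathbb B(z,r)$ is the open Euclidean disk, $\mathbb H_y:=\{\operatorname{Im}w>y\}$ and $\mathbb H:=\mathbb H_0$. The distance from $x$ to $\mathbb Z$ is $\|x\|$.
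2. Squares are closed, with sides parallel to the axes. $2S$ is the concentric double of $S$.
3. A *conformal embedding* $\psi$ is injective, and either holomorphic or antiholomorphic. Its scaling factor is $|\psi'|$.
4. $x\preccurlyeq y$ and $x=O(y)$ mean $|x|\le Cy$, and $x\asymp y$ means $x\preccurlyeq y\preccurlyeq x$. The constant is universal in Sections 2 and 3, and depends only on $d$ afterwards.
5. Integrals over planar sets are taken with respect to area.

### 2.2. An energy estimate

Let $R$ be a rational map of degree at least $2$ with $R(\infty)\ne\infty$. Let $P\subset\mathbb C$ be a set of $N\ge2$ points containing all finite critical values of $R$. For $z\notin P$ put
$$\delta(z):=\operatorname{dist}(z,P),\qquad m(z):=\frac1{\delta(z)}\ \min_g\ \sup_{\mathbb B(z,\delta(z)/2)}|g-\mathrm{id}|,$$
where $g$ runs over the branches of $R^{-1}$ on $\mathbb B(z,\delta(z))$. The function $m:\mathbb C\setminus P\to[0,\infty]$ is continuous. We use two elementary facts.

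- **(U)** Distinct branches of $R^{-1}$ on a domain in $\mathbb C\setminus P$ have disjoint images. So by Rouché's theorem, at most one branch satisfies $|g-\mathrm{id}|\le r/2$ on a disk of radius $r$.
- **(S)** Univalent meromorphic maps of a domain that converge to the identity on a subdisk converge to it locally uniformly. This follows from Montel's theorem.

Below, $\epsilon_0>0$ is a small universal constant. For $\tau>0$ set
$$T_\tau:=\bigcup_{m(z)=\tau}\mathbb B(z,\delta(z)/20).$$

**Lemma 2.1.** *There exists $\tau\in[\epsilon_0,2\epsilon_0]$ such that $\int_{T_\tau}\delta^{-2}\preccurlyeq N$.*

*Proof.* Let $\omega(z)$ be the oscillation of $\min\{m,2\epsilon_0\}$ on $\mathbb B(z,\delta(z)/10)$. The set of $\tau\in[\epsilon_0,2\epsilon_0]$ with $z\in T_\tau$ has length at most $\omega(z)$. By Fubini's theorem it suffices to prove $\int\omega\,\delta^{-2}\preccurlyeq N$.

*Step 1: The thick part.* Let $p\in P$ be a point nearest to $z$. Call $z$ thick if some $p'\in P$ satisfies $10^{-3}\le|p'-p|/\delta(z)\le10^3$. At a thick point, comparison with $\mathbb C\setminus\{p,p'\}$ shows that $1/\delta$ is bounded by a multiple of the hyperbolic density of $\mathbb C\setminus P$. This surface has area $2\pi(N-1)$, so the thick points contribute $O(N)$.

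If $z$ is not thick, then $Q:=P\cap\mathbb B(p,10^{-3}\delta(z))$ satisfies $\operatorname{dist}(Q,P\setminus Q)>\operatorname{diam}Q$. Any two subsets of $P$ with this property are disjoint or nested, so there are at most $2N$ of them.

Fix such a set $Q$, translate so that $0\in Q$, and put $r:=\operatorname{diam}Q\ge0$ and $r':=\operatorname{dist}(0,P\setminus Q)\le\infty$. The annulus $\mathcal A:=\{r<|\zeta|<r'\}$ avoids $P$. The points $z$ associated with $Q$ lie in $\mathcal A':=\{250r<|\zeta|<r'/250\}$. It remains to show that $\int_{\mathcal A'}\omega\,\delta^{-2}\preccurlyeq1$.

*Step 2: One branch in each annulus.* Let $z\in\mathcal A'$ and $\omega(z)>0$. Then $m<2\epsilon_0$ somewhere in $\mathbb B(z,\delta(z)/10)$. If $\epsilon_0$ is small, (S) and (U) show that the corresponding branch $g$ continues to a single-valued function with
$$|g(\zeta)-\zeta|\le|z|/100\qquad\text{for }|z|/4\le|\zeta|\le4|z|.\tag{2.1}$$
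Hence $g$ is a univalent meromorphic function on all of $\mathcal A$.

This branch does not depend on $z$. Let $g_1,g_2$ come from points of moduli $\rho_1\le\rho_2$. If $\rho_2\le4\rho_1$, then $g_1=g_2$ by (U). Otherwise, suppose $g_1\ne g_2$. The annulus $g_1(\{\rho_1<|\zeta|<r'\})$ then lies between the curves $g_1(\{|\zeta|=\rho_1\})$ and $g_2(\{|\zeta|=\rho_2\})$. Comparing moduli gives $r'\le2\rho_2$, which is false.

*Step 3: The oscillation in each annulus.* Let $s_1\ge0$ and $s_2\le\infty$ be the infimum and supremum of $|z|$ over the points $z\in\mathcal A'$ with $\omega(z)>0$. By (2.1) and univalence, $g$ has no pole in $\{s_1/4<|\zeta|<4s_2\}$. The maximum principle gives $|g(\zeta)/\zeta-1|\le1/25$ there. By the Laurent expansion, there is a constant $\lambda$ such that
$$g(\zeta)/\zeta-1=\lambda+O\big(s_1/|\zeta|+|\zeta|/s_2\big)\qquad\text{for }s_1/3<|\zeta|<3s_2.$$
Also $\delta(\zeta)=|\zeta|+O(r)$ and $r\le s_1$. By (U), the function $\min\{m,2\epsilon_0\}$ can be computed with $g$ alone in this range, so it equals $\min\{\frac32|\lambda|,2\epsilon_0\}$ up to an error of the same order. Thus $\omega(z)\preccurlyeq s_1/|z|+|z|/s_2$ for $s_1\le|z|\le s_2$, and the required integral is bounded. ∎

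Where $m(z)\le2\epsilon_0$, put $X(z):=g(z)-z$ with $g$ the minimizing branch. By (U), $X$ extends holomorphically to the union of the corresponding disks $\mathbb B(z,\delta(z)/20)$. Fix a nonempty subset $P_0\subset P$ and set
$$u(z):=\log|X(z)|-\log\operatorname{dist}(z,P_0).$$

**Lemma 2.2.** *For all $s\in\mathbb R$ and $M>0$,*
$$\int_{\{m<\epsilon_0\}\cap\{s<u<s+M\}}|\nabla u|^2\preccurlyeq NM.$$

*Proof. Step 1: A cutoff function.* Take $\tau$ from Lemma 2.1. Let $Z:=\{m\le\tau\}$ and
$$\eta(z):=\max\{0,\,1-25\operatorname{dist}(z,Z)/\delta(z)\}.$$
Then $\eta=1$ on $Z$ and $|\nabla\eta|\preccurlyeq1/\delta$. Moreover $\nabla\eta=0$ almost everywhere outside $T_\tau$.

By Lemma 2.1, the set $\{m=\tau\}$ accumulates neither at $P$ nor at $\infty$. So $\eta$ is identically $0$ or $1$ near each of these points. Near $\infty$ it is $0$, because $R(\infty)\ne\infty$. If it is $1$ near $p\in P$, then $X$ is bounded there and extends to $p$. Thus $\eta$ is Lipschitz with compact support in $\mathbb C$, and $X$ is holomorphic near this support.

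Suppose $m(z)=\tau$, and rescale $\mathbb B(z,\delta(z))$ to $\mathbb D$. The function $g-\mathrm{id}$ has supremum at least $\epsilon_0$ on $\mathbb B(0,1/2)$. By (S) it is bounded by $1$ on $\mathbb B(0,3/4)$. So on $\mathbb B(0,1/4)$ its logarithmic derivative is a sum of boundedly many terms $1/(\zeta-\zeta_i)$ and a bounded function. In particular it has bounded $L^1$ norm.

By Vitali's lemma and Lemma 2.1, $T_\tau$ is covered by $O(N)$ disks $\mathbb B(z,\delta(z)/4)$ with $m(z)=\tau$. Therefore
$$\int|\nabla\eta|\,\big(|X'/X|+1/\delta\big)\preccurlyeq N.\tag{2.2}$$

*Step 2: Integration by parts.* The measure $\Delta\log|X|$ is positive. By (2.2), the integral of $\eta$ against it is $O(N)$. Next, the function
$$\sum_{p\in P_0}\log|z-p|-\log\operatorname{dist}(z,P_0)=\max_{p\in P_0}\sum_{p'\in P_0\setminus\{p\}}\log|z-p'|$$
is subharmonic with Riesz mass at most $2\pi N$. So $\Delta\log\operatorname{dist}(\cdot,P_0)$ has total variation at most $4\pi N$, and $\int\eta\,d|\Delta u|\preccurlyeq N$.

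Let $v:=\min\{\max\{u-s,0\},M\}$. It is constant near the logarithmic poles of $u$, hence Lipschitz near the support of $\eta$. Using (2.2) again,
$$\int\eta|\nabla v|^2=\int\eta\,\nabla v\cdot\nabla u=-\int\eta v\,d(\Delta u)-\int v\,\nabla\eta\cdot\nabla u\preccurlyeq NM.\qquad∎$$

## 3. Renormalization in a chart

For irrational $\alpha\in(0,1/2)$, let $\mathcal S(\alpha)$ be the set of univalent maps $F:\mathbb H\to\mathbb C$ with $F(w+1)=F(w)+1$ and $F(w)-w\to\alpha$ as $\operatorname{Im}w\to\infty$. These maps are lifts, under $w\mapsto e^{2\pi iw}$, of univalent maps of $\mathbb D$ fixing $0$. By Koebe's theorem there is a universal $y_0\ge2$ such that
$$|F(w)-w-\alpha|\le e^{-6\operatorname{Im}w}\qquad\text{for }\operatorname{Im}w\ge y_0.\tag{3.1}$$
We say that $w$ *survives $k$ steps* if $F^{\circ j}(w)\in\mathbb H$ for $0\le j\le k$. By (3.1), if $y\ge y_0+1$, then every point of $\mathbb H_y$ survives $\lfloor y\rfloor$ steps.

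Write $A:=1/\alpha$, and let $Y_0$ be a large universal constant. A *chart* for $F$ consists of a number $Y\ge Y_0$, a univalent map $\chi:\mathbb H\to\mathbb H$ and a holomorphic map $G:\mathbb H\to\mathbb C$ such that:

- **(C1)** $\chi(t+A)=\chi(t)+1$, $|\chi'|\le1/2$, $G(t+A)=G(t)+A$, and $F\circ\chi=\chi\circ G$ on $G^{-1}(\mathbb H)$;
- **(C2)** $|G(t)-t-1|\le\min\{10^{-3},Y/\operatorname{Im}t\}$;
- **(C3)** $|\operatorname{Im}G^{\circ j}(t)-\operatorname{Im}t|\le Y$ whenever $\operatorname{Im}t\ge2Y$ and $|j|\le5A$.

By (C2), $G$ is injective on $\mathbb H_2$ and its inverse is defined on $\mathbb H_3$.

**Lemma 3.1.** *There is a universal constant $C_1$ such that every chart for $F$ yields a map $F_1\in\mathcal S(\|1/\alpha\|)$ and a conformal embedding $\Phi$ of*
$$W:=\{\operatorname{Im}t\ge C_1Y,\ -A-\operatorname{Im}t\le\operatorname{Re}t\le0\}$$
*with the following properties.*

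*(a) On $W$,*
$$\big||\Phi'(t)|-1\big|\le\min\Big\{\frac1{10},\frac{C_1Y}{\operatorname{Im}t}\Big\},\qquad\operatorname{Im}\Phi(t)\ge\operatorname{Im}t-C_1Y\log\frac{\operatorname{Im}t}Y.$$

*(b) If $t\in W$ and $\Phi(t)$ survives $k$ steps under $F_1$, then $\chi(t)$ survives $k$ steps under $F$.*

*(c) For every open set $Q\subset\mathbb H$ of diameter at most $1/2$, there is a conformal embedding $\Xi:Q\to\mathbb H$ that does not increase distances and respects first returns. That is, suppose the $F_1$-orbit of $\zeta\in Q$ stays in $\mathbb H$ until its first return $\zeta'$ to $Q$ modulo $1$. Then the $F$-orbit of $\Xi(\zeta)$ stays in $\mathbb H$ until its first return to $\Xi(Q)$ modulo $1$, and this return is $\Xi(\zeta')$.*

*Proof. Step 1: The Fatou coordinate.* Let $\Sigma$ be the half-strip bounded by the ray $i[4Y,\infty)$, its image under $G$, and the segment joining their endpoints. We include the left side in $\Sigma$ but not the right side. Gluing the two sides by $G$ gives an annulus. Embedding it essentially in $\mathbb C/\mathbb Z$ and lifting, we obtain a map $\Phi$ on $\Sigma$ that is injective modulo $1$ and satisfies $\Phi\circ G=\Phi+1$.

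Let $W_0:=\{\operatorname{Im}t>20Y,\ |\operatorname{Re}t|<3A+10\operatorname{Im}t\}$. Apply (C3) for the first $4A$ steps and (C2) afterwards. This shows that the forward or backward orbit of $t\in W_0$ reaches $\Sigma$ while staying above the height $0.9\operatorname{Im}t$. So the functional equation extends $\Phi$ to a univalent map on $W_0$.

If $\operatorname{Im}t\ge40Y$ and $|\operatorname{Re}t|\le3A+4\operatorname{Im}t$, then $\mathbb B(t,\operatorname{Im}t/2)\subset W_0$. Koebe's theorem gives
$$1=\Phi(G(t))-\Phi(t)=\Phi'(t)\,(G(t)-t)\,(1+O(1/\operatorname{Im}t)).$$
Hence $|\Phi'(t)-1|\le1/10$ and $|\Phi'(t)-1|\preccurlyeq Y/\operatorname{Im}t$ at these points.

Normalize $\Phi(40iY)=40iY$. Integrating vertically and then horizontally, we get
$$\operatorname{Im}\Phi(t)=\operatorname{Im}t+O\big(Y\log(\operatorname{Im}t/Y)\big)\tag{3.2}$$
for $\operatorname{Im}t\ge40Y$ and $|\operatorname{Re}t|\le2\operatorname{Im}t$. Since $\operatorname{Im}\Phi$ is constant on orbits, (C3) extends (3.2) to $\operatorname{Im}t\ge50Y$ and $|\operatorname{Re}t|\le A+\operatorname{Im}t$.

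By (3.2), $\Phi(\Sigma\cap\mathbb H_{60Y})$ covers $\mathbb H_{CY}$ modulo $1$ for a universal $C$. Subtract $iCY$ from $\Phi$. Then (a) holds, and every $\zeta\in\mathbb H$ is uniquely of the form $\Phi(t)+n$ with $t\in\Sigma\cap\mathbb H_{60Y}$ and $n\in\mathbb Z$.

*Step 2: The return map.* Let $a$ be the integer nearest to $A$, and put
$$F_1(\Phi(t)+n):=\Phi(t-A)+n+a.$$
This map is holomorphic because $G$ commutes with translation by $A$. It is injective because distinct points of $\Sigma$ lie on distinct $G$-orbits. Since $\Phi'\to1$ at the upper end, $F_1-\mathrm{id}\to a-A$.

By construction, an orbit passing through $t_0\in\Sigma$ with $\Phi(t_0)\in\mathbb H$ next meets $\Sigma+A$ at a point $t_1+A$ with $\Phi(t_1)\equiv F_1(\Phi(t_0))$ modulo $1$. It stays in $\mathbb H$ in between. If $\Phi(t_0)$ survives $k$ steps, the orbit therefore passes through points $t_j+jA\in\Sigma+jA$ with $\Phi(t_j)\equiv F_1^{\circ j}(\Phi(t_0))$, for $0\le j\le k$. The forward orbit of every point of $W$ meets $\Sigma$, so (b) follows.

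For (c), translate $Q$ by an integer so that it meets $\Phi(\Sigma)$, and put $\Xi:=\chi\circ\Phi^{-1}$. This map is defined on a disk containing $Q$, and $|\Xi'|\le1$ there. The $G$-orbit of $\Phi^{-1}(\zeta)$ meets $\Phi^{-1}(Q)+jA$ exactly when $F_1^{\circ j}(\zeta)\in Q$ modulo $1$. It does so at most once for each $j$, and in increasing order of $j$. This proves (c).

Finally, if $a-A<0$, compose $\Phi$ with $\zeta\mapsto-\bar\zeta$ and conjugate $F_1$ accordingly. ∎

The first chart we use is Yoccoz's.

**Lemma 3.2.** *Let $h$ be sufficiently large and $\log A\le\sqrt h$. Then $F$ has a chart such that $\Lambda:=\Phi\circ\chi^{-1}$ is defined on $\{\operatorname{Im}w\ge h,\ -1-\frac12\operatorname{Im}w\le\operatorname{Re}w\le0\}$ and satisfies*
$$\big||\Lambda'(w)|/A-1\big|\le3/\sqrt h,\qquad\operatorname{Im}\Lambda(w)\ge(1-3/\sqrt h)\,A\operatorname{Im}w.$$

*Proof.* Take $\chi(t):=\alpha t+i(\log A+y_0)$, $G:=\chi^{-1}\circ F\circ\chi$ and $Y:=Y_0A$. By (3.1), $|G(t)-t-1|\le10^{-3}e^{-\operatorname{Im}t/A}$, which gives (C2) and (C3). For $w$ as above, $t=\chi^{-1}(w)$ lies in $W$ and $\operatorname{Im}t\ge A(\operatorname{Im}w-2\sqrt h)$. Now apply Lemma 3.1(a). ∎

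## 4. A doubling inequality for the renormalizations

Let $f\in\mathcal R_d(\alpha)$. After conjugating by $z\mapsto\bar z$ if necessary, $f$ has a lift $F_0\in\mathcal S(\|\alpha\|)$. A *renormalization of $f$* is any map obtained from $F_0$ by finitely many applications of Lemma 3.1, with arbitrary charts.

**Proposition 4.1.** *There exist a universal $r_0>0$ and a number $\epsilon_1=\epsilon_1(d)>0$ with the following property. Let $F$ be a renormalization of $f$ and $E:=F-\mathrm{id}$. If $Q:=\mathbb B(a,1/4)\subset\mathbb H$ and $|E|\le\epsilon_1$ on $Q$, then*
$$\sup_{\mathbb B(a,2r_0)}|E|\preccurlyeq\sup_{\mathbb B(a,r_0)}|E|.$$

*Proof. Step 1: Disjoint copies in the plane of $f$.* Apply Lemma 3.1(c) repeatedly and project by $w\mapsto e^{2\pi iw}$. We obtain a conformal embedding $\psi:Q\to\mathbb D$. After conjugating $f$ by $z\mapsto\bar z$ if necessary, we may assume that $\psi$ is holomorphic.

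For $w\in Q':=\mathbb B(a,1/5)$ we have $F(w)\in Q$. So the $f$-orbit of $\psi(w)$ stays in $\mathbb D$ until its first return to $\psi(Q)$, and this return is $\psi(F(w))$.

The return time is constant on $Q'$. Some value $q$ occurs for uncountably many $w$, so $f^{\circ q}\circ\psi=\psi\circ F$ on $Q'$. If a point returned earlier, then so would its neighbors. The same identity would then hold for some $q'<q$, which is impossible since $d\ge2$.

As $f$ is injective on $\mathbb D$, the maps $\psi_j:=f^{\circ j}\circ\psi$, $0\le j<q$, are univalent on $Q'$ and have pairwise disjoint images. With $R:=f^{\circ q}$ we have $R\circ\psi_j=\psi_j\circ F$ on $\mathbb B(a,1/6)$. By sending a non-periodic point outside $\overline{\mathbb D}$ to $\infty$, we may assume $R(\infty)\ne\infty$.

*Step 2: Setting up Lemma 2.2.* Choose $r_0$ so small that, by Koebe's theorem, each $\psi_j$ multiplies distances in $\mathbb B(a,100r_0)$ by $\lambda_j:=|\psi_j'(a)|$ up to a factor in $[0.9,1.1]$. Let
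$$P_0:=\{\psi_j(a+10r_0):0\le j<q\}.$$
Let $P$ consist of $P_0$, the finite critical values of $R$, and one further point. Then $2\le N\le2dq$.

Let $w\in\mathbb B(a,3r_0)$ and $z:=\psi_j(F(w))$. For small $\epsilon_1$, disjointness gives
$$5r_0\lambda_j\le\operatorname{dist}(z,P_0)\le15r_0\lambda_j.$$
So $g:=\psi_j\circ F^{-1}\circ\psi_j^{-1}$ is a branch of $R^{-1}$ on $\mathbb B(z,\delta(z))$, and $|g-\mathrm{id}|\le2\epsilon_1\lambda_j$ there. Whenever $\delta(z)>2\epsilon_1\lambda_j/\epsilon_0$, it follows that
$$m(z)<\epsilon_0\qquad\text{and}\qquad u(z)=\log|E(w)|+O(1).\tag{4.1}$$

For at least half of the indices $j$, the set $\psi_j(Q')$ contains at most $4d$ points of $P$. For such $j$, (4.1) holds on a set $\Omega_j$ obtained from $\mathbb B(a,3r_0)$ by removing at most $4d$ disks of radius $O(\epsilon_1)$.

*Step 3: Comparing energies.* Write $e^s$ and $e^{s+M}$ for the suprema of $|E|$ on $\mathbb B(a,r_0)$ and $\mathbb B(a,2r_0)$. Let $v_j$ be the truncation of $u\circ\psi_j\circ F$ to $[s,s+M]$.

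If $\epsilon_1$ is small, then $\Omega_j$ contains at least half of the circles $|w-a|=\rho$ with $2r_0<\rho<3r_0$. It also contains at least half of the radial segments $r_0\le|w-a|<3r_0$. By (4.1) and the maximum principle, each such circle contains a point where $v_j\ge s+M-O(1)$. Each such segment starts at a point where $v_j\le s+O(1)$.

The integral of $|\nabla v_j|$ along a circle and a segment together is thus at least $M-O(1)$. If $M$ is large, averaging and the Cauchy–Schwarz inequality give $M^2\preccurlyeq\int_{\Omega_j}|\nabla v_j|^2$.

Now sum over $j$. Conformal invariance of the Dirichlet integral, disjointness and Lemma 2.2 yield
$$qM^2\preccurlyeq NM\le2dqM.$$
Hence $M\preccurlyeq1$. ∎

**Corollary 4.2.** *There exist $y_1$ and $k_0$, depending only on $d$, with the following property. Let $F\in\mathcal S(\beta)$ be a renormalization of $f$ with $\beta\le\epsilon_1/2$. Then $E=F-\mathrm{id}$ has at most $k_0$ zeros modulo $1$ in $\mathbb H_{y_1}$. Moreover $|E'/E|\preccurlyeq1$ at all points of $\mathbb H_{y_1}$ at distance at least $1/2$ from the zeros.*

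*Proof.* By (3.1) we can choose $y_1$ so that $|E|\le\epsilon_1$ on $\mathbb H_{y_1-3}$. Applying Proposition 4.1 along chains of disks gives $\sup_{\mathbb B(a,1)}|E|\preccurlyeq\sup_{\mathbb B(a,r_0)}|E|$ for $a\in\mathbb H_{y_1-1}$. By normal families, $E$ has boundedly many zeros in $\mathbb B(a,3/4)$, and
$$|E'(a)/E(a)|\preccurlyeq1+1/\operatorname{dist}(a,E^{-1}(0)).$$
In particular $|E'/E|\preccurlyeq1$ on some horizontal line of height between $y_1-1$ and $y_1$. The argument principle in the coordinate $e^{2\pi iw}$ bounds the number of zeros above this line. ∎

## 5. Passing a very large entry

Set $\ell:=3k_0+3$. The constants implied in the next proposition do not depend on $h$ or $\beta$.

**Proposition 5.1.** *Let $h$ be sufficiently large, depending on $d$. Let $F\in\mathcal S(\beta)$ be a renormalization of $f$ with $\log(1/\beta)>\sqrt h$. Then $F$ has a chart whose return map $F_1$ has the following property.*

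*For every square $S\subset\mathbb H_h$ of side $\ell$, there exist $r\succcurlyeq e^{\sqrt h}$, a disk $B\subset\mathbb H_r$ of radius $r$, and a conformal embedding $\Xi:B\to S$ with $|\Xi'|\asymp1/r$. If $\zeta\in B$ survives $k$ steps under $F_1$, then $\Xi(\zeta)$ survives $k$ steps under $F$.*

*Proof.* Put $A:=1/\beta$. This number has no upper bound in terms of $h$, so (C3) is the delicate condition.

*Step 1: A flat metric.* By Corollary 4.2 there is $y\in[\sqrt h,\sqrt h+\ell]$ such that $E$ has no zero in the band $|\operatorname{Im}w-y|\le1$. By (3.1) and Cauchy's estimates, $E$, $E'$ and $E''$ are $O(e^{-\sqrt h})$ on $\mathbb H_{y-1}$. Put
$$V:=\frac E{1+E'/2}.$$
Then $|V|\preccurlyeq e^{-\sqrt h}$, and $|V'/V|\preccurlyeq1$ at distance at least $1/2$ from the zeros.

Give the half-cylinder $\overline{\mathbb H_y}/\mathbb Z$, with the zeros of $V$ removed, the flat metric $|dw/V|$. This is a complete surface with one boundary circle. Let $L$ be the length of that circle. Then $L\succcurlyeq e^{\sqrt h}$, and $|V|\asymp1/L$ for $|\operatorname{Im}w-y|\le1/2$.

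The total absolute curvature of the boundary is $\int_0^1|\operatorname{Im}(V'/V)(x+iy)|\,dx\preccurlyeq1$. Every point is joined to the boundary by a shortest geodesic, which is normal to the boundary. Hence the $\sigma$-neighborhood of the boundary has flat area at most
$$L\sigma+O(\sigma^2).\tag{5.1}$$

*Step 2: The cylinder of closed trajectories.* Near the upper end, $\int dw/V$ equals $Aw$ plus a bounded periodic function. Its inverse $\varphi$ is defined on a half-plane and satisfies
$$\varphi'=V\circ\varphi,\qquad\varphi(t+A)=\varphi(t)+1.$$
Take the largest upper half-plane to which $\varphi$ extends with values in $\mathbb H_y$. It exists by Liouville's theorem, and after a translation it is $\mathbb H$. The map $\varphi$ is univalent on $\mathbb H$, because $\varphi(t)=\varphi(t')$ implies $\varphi(t+is)=\varphi(t'+is)$ for all $s>0$.

Let $\rho(t)$ be the flat distance from $\varphi(t)$ to the boundary. This function is $1$-Lipschitz and $A$-periodic, and $\rho(t)\ge\operatorname{Im}t$. By completeness, $\varphi$ continues to $\mathbb B(t,\rho(t))$ with values in $\mathbb H_y$. By maximality of the half-plane, $\rho$ must therefore tend to $0$ at some real point. Translating this point to $0$, we get
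$$\rho(is)=s\qquad\text{for all }s>0.\tag{5.2}$$

We claim that $\varphi$ is univalent on $\mathbb B(t,\rho(t)/4)$ for every $t\in\mathbb H$. Otherwise $\varphi(t+\tau)=\varphi(t)$ for some $\tau$ with $0<|\tau|<\rho(t)/2$. The trajectory of the vector field $\tau V$ through $\varphi(t)$ is then a Jordan curve $\gamma\subset\mathbb C$.

If $\tau$ is real, $\gamma$ is also a trajectory of $V$. If not, $V$ is everywhere transverse to $\gamma$. In both cases the trajectory $x\mapsto\varphi(t+x)$ stays bounded as $x\to+\infty$ or as $x\to-\infty$. This contradicts $\varphi(t+A)=\varphi(t)+1$.

*Step 3: The error in one step.* Let $w=\varphi(t)$, with $\rho=\rho(t)$ large. By the claim and Koebe's theorem, $|E|\asymp|E(w)|$ on a disk about $w$ of radius comparable to $\rho|E(w)|$. On the concentric disk of half the radius, Cauchy's estimates give $|E'|\preccurlyeq1/\rho$ and $|E(w)E''|\preccurlyeq1/\rho^2$. Thus $F(w)=\varphi(\tilde G(t))$, where
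$$\tilde G(t)-t=\int_w^{w+E(w)}\frac{1+E'/2}{E}=\int_0^1\Big(1+\big(\tfrac12-x\big)E'(w)+O(\rho^{-2})\Big)dx=1+O(\rho(t)^{-2}).\tag{5.3}$$

*Step 4: The error in one turn.* Put $Y:=\kappa L$, where $\kappa=\kappa(d)\in(0,1)$ will be fixed in Step 5. For $\sigma\ge s\ge Y$, let
$$I:=\{x\in[0,A):\rho(x+is)\le\sigma\}.$$
The map $\varphi$ sends $I+i[s,s+\sigma]$ injectively into the $2\sigma$-neighborhood of the boundary, and it is a local isometry. By (5.1), $I$ has length $O(\sigma/\kappa)$. Summing over dyadic values of $\sigma$ gives
$$\int_0^A\frac{dx}{\rho(x+is)^2}\preccurlyeq\frac1{\kappa s}.$$

Consider a forward or backward $\tilde G$-orbit starting at height $s\ge Y$. As long as its height stays within $1$ of $s$, its real part moves by almost exactly $1$ at each step. So the errors in (5.3) over $5A$ steps add up to $O(1/(\kappa Y))$. For large $h$ this is less than $1/2$. By induction, the height stays within $1$ of $s$ for all $5A$ steps.

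It follows that $Y$, $\chi(t):=\varphi(t+iY)$ and $G(t):=\tilde G(t+iY)-iY$ form a chart.

*Step 5: A disk in every square.* The vertical range of $S$ contains a band $|\operatorname{Im}w-y'|\le1$ without zeros of $E$. By (5.2), the curve $s\mapsto\varphi(is)$ runs from the height $y$ to the upper end. So it meets the height $y'$ at some point $w_*=\varphi(is_*)$. An integer translate of $\mathbb B(w_*,1/2)$ lies in $S$, and $|V|\asymp|V(w_*)|$ on this disk.

Let $50r$ be the flat distance from $w_*$ to $\partial\mathbb B(w_*,1/2)$. Then $r\asymp1/|V(w_*)|\succcurlyeq e^{\sqrt h}$. By (5.2), $s_*$ is the flat distance from $w_*$ to the boundary circle. Hence
$$s_*\ge50r\qquad\text{and}\qquad s_*\succcurlyeq L=Y/\kappa,$$
with a constant independent of $\kappa$.

Translate the disk $\mathbb B(i(s_*-Y),5r)$ by a multiple of $A$ so that its rightmost real part lies in $(-A,0]$, and call the result $B_0$. If $\kappa$ is small enough, then $B_0\subset W$, and Lemma 3.1(a) gives $\operatorname{Im}\Phi\ge s_*/2>r$ on $B_0$. By Koebe's theorem, $\Phi(B_0)$ contains a disk $B$ of radius $r$.

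Let $\Xi$ be $\chi\circ\Phi^{-1}$ followed by the appropriate integer translation. Then $\Xi(B)\subset S$ and $|\Xi'|\asymp|V(w_*)|\asymp1/r$. The statement on survival is Lemma 3.1(b). ∎

## 6. The proof of Theorem 1.1

*Step 1: The levels.* Put $\alpha_0:=\|\alpha\|$ and $\alpha_{n+1}:=\|1/\alpha_n\|$. Fix a large number $h_0=h_0(d)$. Starting from the lift $F_0$, we define $h_n$ and $F_n\in\mathcal S(\alpha_n)$ by induction.

- If $\log(1/\alpha_n)\le\sqrt{h_n}$, we call the level $n$ *tame*. We obtain $F_{n+1}$ from Lemma 3.2 and put $h_{n+1}:=\frac32h_n$.
- Otherwise we call it *wild*. We obtain $F_{n+1}$ from Proposition 5.1 and put $h_{n+1}:=e^{\sqrt{h_n}/2}$.

In both cases $h_{n+1}\ge\frac32h_n$. So $\sum h_n^{-1/2}$ is as small as we wish when $h_0$ is large.

Let $n_1<n_2<\cdots$ be the wild levels, and put $H_j:=h_{n_j+1}$. Then $H_{j+1}\ge e^{\sqrt{H_j}/2}$, so $H_{j+2}\ge e^{H_j}$. Therefore
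$$\log^*H_j\ge j/2.\tag{6.1}$$

A *piece of level $n$* is a set $\psi(S)$ with the following properties:

- $S$ is a square of side $100\ell$ with $2S\subset\mathbb H_{h_n}$;
- $\psi:2S\to\mathbb H$ is a conformal embedding with $|\psi'|\le1$;
- $\psi(w)$ survives at least as many steps under $F_0$ as $w$ does under $F_n$.

All points of such a piece survive $\lfloor h_n\rfloor$ steps under $F_0$.

*Step 2: Tame levels cost nothing.* Let $\psi(S)$ be a piece of level $n$, and suppose that the levels $n,\dots,n'-1$ are tame. Put $\Pi:=\prod_{n\le i<n'}\alpha_i^{-1}$. We claim that there is a conformal embedding $\Theta:2S\to\mathbb H_{h_{n'}}$ such that
$$\Pi/2\le|\Theta'|\le2\Pi,\qquad\operatorname{Im}\Theta\ge h_n\Pi/2,\tag{6.2}$$
and $w$ survives at least as many steps under $F_n$ as $\Theta(w)$ does under $F_{n'}$.

For $n'=n$, take the identity. Suppose that $\Theta$ has been constructed and that $n'$ is tame. By (6.2), the diameter of $\Theta(2S)$ is at most $600\ell\,\Pi$, which is less than half of its least height. So an integer translate of $\Theta(2S)$ lies in the domain of the map $\Lambda$ of Lemma 3.2, and we compose with $\Lambda$.

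The new image lies in $\mathbb H_{h_{n'+1}}$ because $1/\alpha_{n'}>2$. The accumulated error factors $\prod(1\pm3/\sqrt{h_i})$ lie in $[1/2,2]$, so (6.2) persists. Survival is preserved by Lemma 3.1(b).

In particular, if no level $n'\ge n$ is wild, then every point of $\psi(S)$ survives forever.

*Step 3: A wild level costs a fixed factor.* Let $n'\ge n$ be the first wild level. By (6.2) and Koebe's theorem, $\Theta(S)$ contains a disk of radius $6\ell\,\Pi$. It therefore contains at least $\Pi^2$ disjoint squares of side $\ell$.

Apply Proposition 5.1 to each of them. Each resulting disk $B$ has radius $r\succcurlyeq h_{n'+1}^2$ and lies in $\mathbb H_{h_{n'+1}}$. It contains a number comparable to $r^2$ of disjoint squares $S'$ of side $100\ell$ with $2S'\subset B$.

The derivative of $\psi\circ\Theta^{-1}\circ\Xi$ is $O(1/r)$. So the images of the squares $S'$ under this map are pieces of level $n'+1$, of diameter at most $1/h_{n'+1}$. They are pairwise disjoint and lie in $\psi(S)$.

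Each set $\Theta^{-1}\circ\Xi(S')$ has area comparable to $(r\Pi)^{-2}$. Together these sets fill a definite proportion of $S$. By Koebe's theorem for $\psi$, the new pieces fill a proportion at least $\theta$ of $\psi(S)$, where $\theta=\theta(d)\in(0,1)$.

*Step 4: The measure.* Generation $0$ consists of the square $S_0$ of side $100\ell$ centered at $i(h_0+200\ell)$, with $\psi=\mathrm{id}$. Step 3 produces generation $j$ from generation $j-1$ whenever $n_j$ exists. The pieces of generation $j$ have diameter at most $1/H_j$.

Give $S_0$ mass $1$, and divide the mass of each piece among its children in proportion to their areas. If there is a last generation, spread the mass of each of its pieces uniformly. This defines a probability measure $\mu$ supported on points that survive forever. Every piece $D$ of generation $j$ satisfies
$$\mu(D)\le\theta^{-j}\operatorname{area}(D).$$

Given $r>0$, let $j\ge1$ be the first index with $1/H_j\le r$, or the last generation if there is no such index. By (6.1), $j\le2\log^*(1/r)+1$. In the first case, the pieces of generation $j$ that meet $\mathbb B(w,r)$ lie in $\mathbb B(w,2r)$. In the second case, $\mu$ has density at most $\theta^{-j}$. In both cases,
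$$\mu(\mathbb B(w,r))\le4\pi\,\theta^{-1-2\log^*(1/r)}\,r^2.$$

Let $\nu$ be the image of $\mu$ under $w\mapsto e^{2\pi iw}$. It is supported on $K(f)$. The square $S_0$ depends only on $d$, so the preimage in $S_0$ of a disk of radius $r$ is covered by $O(1)$ disks of radius $r$. The theorem follows. ∎

## 7. The proofs of Theorems 1.2 and 1.3

**The proof of Theorem 1.2.** After passing to an iterate and changing coordinates, the Cremer point is the fixed point $0$. A rational map has only finitely many non-repelling cycles (see [Mi]). After rescaling, we may therefore assume that $f$ is holomorphic and injective near $\overline{\mathbb D}$, and that $0$ is the only non-repelling periodic point in $\overline{\mathbb D}$.

We show that $K(f)\subset J(f)$. By Sullivan's theorem and the classification of periodic Fatou components [Mi], a Fatou orbit either converges to an attracting or parabolic cycle, or lands in a rotation domain. For an orbit in $\mathbb D$ the first case is excluded, and so is landing on the center of a Siegel disk.

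In the remaining case, the closure of the orbit contains an invariant curve $\gamma$ of a rotation domain, all of whose images lie in $\overline{\mathbb D}$. By the maximum principle, all iterates map the disk bounded by $\gamma$ into $\overline{\mathbb D}$. This disk then lies in the Fatou set, so it contains the center of a Siegel disk. This is a contradiction.

Hence the measure $\nu$ of Theorem 1.1 is supported on $J(f)$. A maximal $\epsilon$-separated subset of its support has at least $b^{-1-\log^*(1/\epsilon)}\epsilon^{-2}$ points. The disks of radius $\epsilon/2$ about these points are disjoint, which gives the first assertion with a larger $b$. The second follows from the mass distribution principle, because $b^{\log^*(1/r)}=o(\log^{\circ k}(1/r))$. ∎

**The proof of Theorem 1.3.** We use the identity $1-[1,a,\dots]=[a+1,\dots]$. By induction, each $\alpha_n$ equals $[a_i,a_{i+1},\dots]$ or $[a_i+1,a_{i+1},\dots]$, where $i=i(n)$ is strictly increasing in $n$. At a wild level we therefore have
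$$H_j^2=e^{\sqrt{h_{n_j}}}<1/\alpha_{n_j}<a_{i(n_j)}+2.$$

Suppose that $n_J$ exists and $J>k$. One of the levels $n_{J-k},\dots,n_J$ corresponds to an entry at most $M$. Hence $H_{J-k}\le\sqrt{M+2}\le e^M$, and (6.1) gives
$$J\le k+2+2\log^*M.$$

So there is a last generation, and its index $J$ satisfies this bound. By Steps 2 and 3 of Section 6, its pieces have total area at least $\theta^J\operatorname{area}(S_0)$, and all their points survive forever. On $S_0$, the map $w\mapsto e^{2\pi iw}$ has bounded multiplicity and its derivative is bounded below, with constants depending only on $d$. Thus $\operatorname{area}(K(f))\succcurlyeq\theta^J$, which proves the theorem. ∎
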